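\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Sp}{\widetilde{Sp}}
\DeclareMathOperator{\real}{Re}
\DeclareMathOperator{\imaginary}{Im}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
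\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
A Hamiltonian isotopy class of positive Lagrangians carries a weak Riemannian metric, and it is an open question whether the associated distance separates points. We show that it does for exact Lagrangians in Stein almost Calabi-Yau manifolds with stably trivial tangent bundle, and in particular in Milnor fibers of every dimension. We assume neither symmetry nor a uniform bound on the phase. In the same setting, we show that a special Lagrangian is a global minimum of Solomon's functional. Both results come from an abelian category of sheaves on which the real part of the holomorphic volume form defines a nonnegative additive length.
\end{abstract}

\title{The metric space of positive Lagrangians in Stein manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
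\maketitle

\section{Introduction}

Let $(X,\omega,J,\Omega)$ be an almost Calabi-Yau manifold of complex dimension $n$, that is, a K\"ahler manifold with a holomorphic volume form. On an oriented Lagrangian $\Lambda\subset X$, the form $\Omega$ is $e^{i\theta}$ times a positive volume form. One calls $\Lambda$ \emph{positive} if the phase $\theta$ takes values in $(-\pi/2,\pi/2)$, and \emph{special} if $\theta$ is constant. Fix a closed, connected, embedded positive Lagrangian, and let $\cO$ consist of the Lagrangians that can be reached from it by a Hamiltonian isotopy through positive Lagrangians. A path $(\Lambda_s)$ in $\cO$ with velocity $v_s$ has as its derivative the function $h_s$ on $\Lambda_s$ determined by
\[
i_{v_s}\omega=dh_s,\qquad \int_{\Lambda_s}h_s\real\Omega=0.
\]
For $p\geq1$, set
\[
d_p(\Lambda_0,\Lambda_1)=\inf\int_0^1\Big(\int_{\Lambda_s}|h_s|^p\real\Omega\Big)^{1/p}ds,
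\]
where the infimum is over paths from $\Lambda_0$ to $\Lambda_1$. Thus $d_2$ is the distance of the Riemannian metric $\Upsilon$ introduced by Solomon~\cite{S1,S2}. He also introduced the functional $\cC$ given by
\[
\cC(\Lambda_1)-\cC(\Lambda_0)=\int_0^1\int_{\Lambda_s}h_s\imaginary\Omega\,ds.
\]
It is convex along geodesics, and its critical points are the special Lagrangians. His program is to study special Lagrangians by minimizing $\cC$ on the nonpositively curved space $(\cO,\Upsilon)$.

Two questions lie at the start of this program: whether $d_2$ is a metric, and whether special Lagrangians minimize $\cC$. Solomon and Yuval~\cite{SY} answered both for $O_n(\R)$ invariant spheres in $A_m$ Milnor fibers, by solving the geodesic equation within the invariant locus. We answer both without symmetry, under the following hypothesis.
\begin{enumerate}
\item[(H)] The manifold $X$ is Stein, its complex tangent bundle is stably trivial, $\omega=d\lambda$, and $\lambda$ is exact on the Lagrangians of $\cO$.
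\end{enumerate}
Apart from exactness, nothing is required of $\omega$, and $\Omega$ is arbitrary. Our main results are the following.

\begin{thm}\label{metric}
Assume \textup{(H)}. Then $d_1(\Lambda_0,\Lambda_1)>0$ for any distinct $\Lambda_0,\Lambda_1\in\cO$. Consequently, $d_p$ is a metric for every $p\geq1$. In particular, $\Upsilon$ makes $\cO$ a metric space.
\end{thm}

\begin{thm}\label{minimum}
Assume \textup{(H)}. For all $\Lambda_0,\Lambda_1\in\cO$,
\[
\cC(\Lambda_0)-\cC(\Lambda_1)\leq\tfrac12\Big(\max_{\Lambda_0}\tan\theta-\min_{\Lambda_0}\tan\theta\Big)\,d_1(\Lambda_0,\Lambda_1).
\]
In particular, a special Lagrangian in $\cO$ is a global minimum of $\cC$.
\end{thm}

A smooth complete intersection in affine space has stably trivial tangent bundle, so we obtain the following.

\begin{cor}
Let $X$ be a smooth affine hypersurface, for example a Milnor fiber, with the induced K\"ahler form and any holomorphic volume form. Then the conclusions of Theorems~\ref{metric} and~\ref{minimum} hold for every class $\cO$ of positive Lagrangians with vanishing first Betti number.
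\end{cor}

The distance of a weak Riemannian metric may vanish identically~\cite{EP,MM}. For the Mabuchi metric, which is the model for $\Upsilon$, nondegeneracy was proved by Chen~\cite{Chen} using geodesics. For positive Lagrangians, geodesics are known only in special situations~\cite{RS,SY,SY2}. Recently, Solomon and Yavetz~\cite{SYav} proved nondegeneracy in compact $X$, under a rationality assumption, for the distance defined by paths along which $|\tan\theta|<1/\epsilon$. They state the question for unrestricted paths as open. The difficulty is that $\real\Omega$ can be negligible on most of the volume of $\Lambda_s$, so that length gives no direct control of the motion. A form of the last assertion of Theorem~\ref{minimum} was obtained by Y.~Li~\cite{YLi}, assuming automatic transversality and a positivity condition for certain moduli spaces of holomorphic curves. Our results are unconditional. They do not cover compact $X$ or nonexact Lagrangians, and we do not construct geodesics.

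Joyce~\cite{Joyce} conjectured that positive Lagrangians form an abelian category. Kapota and Solomon~\cite{KapS} deduce this from conjectures on special Lagrangians with boundary, and Haiden, Katzarkov, Kontsevich and Pandit~\cite{HKKP} propose to view Hamiltonian isotopic Lagrangians as different metrics on one object. We realize enough of this picture using microlocal sheaves. The Lagrangians of a path become subobjects of a single object in an abelian category, on which $\real\Omega$ defines a length. The quotients of $S_0+S_1$ by the subobjects $S_0,S_1$ of the endpoints then bound the length of the path from below, much as envelopes do in the work of Darvas~\cite{Darvas}.

The category comes from a continuous version of a Bridgeland stability condition~\cite{Br}. For the flat volume form on $\C^N$ we construct it one coordinate at a time. This induction is modeled on Y.~Liu's construction for products with a curve~\cite{Liu}, and our use of interlacing and of translation invariance is influenced by C.~Li~\cite{CLi}. We then deform the volume form, adapting Bridgeland's deformation theorem, until a large part of $X\times\C^{N-n}$ appears inside $\C^N$.

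Section~\ref{background} recalls Legendrian lifts and the facts about sheaves that we need. Section~\ref{gauges} studies t-structures with a length function. Sections~\ref{flat} and~\ref{variable} treat flat and variable volume forms respectively. Theorems~\ref{metric} and~\ref{minimum} are proved in Section~\ref{lagrangians}.

\section{Background}\label{background}

\subsection{Legendrian lifts}
Give $X\times\R$ the contact form $\alpha=dt+\lambda$. The \emph{Hamiltonian} of a Legendrian isotopy with velocity $v$ is $\alpha(v)$, and the isotopy is \emph{nonnegative} if $\alpha(v)\geq0$. A path in $\cO$ with derivative $h_s$ lifts to a Legendrian isotopy with Hamiltonian $-h_s$.

A form $\rho$ of middle degree is \emph{primitive} if $\omega\wedge\rho=0$. If $\rho$ is closed and primitive, then $\alpha\wedge\rho$ is closed. Its integral over the trace of a Legendrian isotopy with Hamiltonian $H$ is $\iint H\rho\,ds$. Under (H) we have $H_{n+1}(X;\R)=0$. So, closing up the lift of a loop in $\cO$ by a translation in $t$ gives a cycle on which $\alpha\wedge\Omega$ integrates to zero. The real part shows that the translation is trivial. The imaginary part then shows that $\cC$ is well defined on $\cO$ up to a constant.

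\subsection{Sheaves}
We use coefficients in $\Bbbk=\mathbb{F}_2$ and regard derived categories as stable $\infty$-categories. Write $z=x+iy\in\C^N=\R^{2N}$ and $dz=dz_1\wedge\dots\wedge dz_N$. Give $J^1\R^N$ the contact form $dt-y\,dx$. Identify it with the codirections on $\R^N\times\R$ that are positive on $\partial_t$, so that $\Bbbk_{\{t\geq u(x)\}}$ has microsupport $j^1u$. Tamarkin's category consists of the complexes $G$ on $\R^N\times\R$ fixed by convolution with $\Bbbk_{[0,\infty)}$ in $t$. We write $\supp G\subset\R^{2N}$ for the closure of the projection of the microsupport of $G$ in $J^1\R^N$. The term \emph{compactly supported} refers to this set. We use the following facts.

\begin{enumerate}[label=(S\arabic*),leftmargin=*]
\item\label{S1} \cite{Tam,GS,AI} Translation in $t$ gives functors $T_s$, and natural morphisms $\tau_\delta:G\to T_\delta G$ for $\delta\geq0$. Each $G$ is the colimit of $T_{-\delta}G$ as $\delta\downarrow0$. We call $G$ \emph{$\delta$-torsion} if $\tau_\delta=0$. Let $\dist(G,G')$ be the infimum of those $\delta$ for which there are morphisms $G\to T_\delta G'$ and $G'\to T_\delta G$ whose two composites are $\tau_{2\delta}$. Such morphisms have $O(\delta)$-torsion cones. Conversely, a morphism with $\delta$-torsion cone has such an approximate inverse. Thus cones of convergent morphisms converge. A sequence $G_1\to G_2\to\cdots$ whose cones are $\delta_i$-torsion, with $\sum\delta_i<\infty$, converges to its colimit. The word \emph{limit} always refers to $\dist$.

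\item\label{S2} \cite{GKS,Tam,Tam2,Chiu,AI2,Kuo} Objects with disjoint compact supports have no morphisms between them. Compactly supported Hamiltonian isotopies act on the category, as do the Heisenberg group and the universal cover $\Sp$ of the linear symplectic group. The flow of $f(x_1)$ acts by $t\mapsto t+f(x_1)$. By conjugation, the flow of $f(\xi)$ acts for every linear function $\xi$. We write $\phi_H$ for the time one flow of $H$. For compactly supported $G$, the distance between $\phi_HG$ and $\phi_{H'}G$ is at most the supremum of $|H-H'|$ on a large ball. If $H\geq0$, there is a natural \emph{continuation morphism} $G\to\phi_HG$, whose cone is supported in $\supp H$. It is invariant under homotopies through nonnegative isotopies. It factors through $\tau_\delta$ if $H\geq\delta$ near the trace of $\supp G$, and equals $\tau_\delta$ if $H=\delta$ there.

\item\label{S3} \cite[\S5.2]{KS}, \cite{KS2} Call $G$ \emph{$R$-Lipschitz} if $|y_j|\leq R$ on $\supp G$ for all $j$. Such a $G$ is a complex of persistence modules on $\R^{N+1}$, ordered by a simplicial cone depending on $R$. Let $\Gamma$ be a grid of mesh $\delta$ parallel to the edges of the cone. Restriction to $\Gamma$ followed by piecewise constant extension is an exact functor $G\mapsto G^\Gamma$, naturally $C_R\delta$-interleaved with the identity.

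\item\label{S4} A \emph{Legendrian sheaf} is a bounded complex that vanishes outside a compact set, whose microsupport at infinity is a smooth closed Legendrian in $J^1\R^N$, and which is simple along it. Let $\Sigma$ be a closed Legendrian with vanishing Maslov class, and let $s>0$ be less than the length of its shortest Reeb chord. Then $\Sigma\cup T_s\Sigma$ carries a Legendrian sheaf~\cite{Gu,KuoLi}. A Legendrian sheaf extends uniquely along any family of embedded Legendrians parametrized by a box. Nonnegative isotopies give continuation morphisms as in~\ref{S2}. If all directions in a convex cone are nonnegative throughout the box, these form a functor on the box, ordered by that cone~\cite{GKS,Zhou,Kuo}.

\item\label{S5} \cite[Chapter~IX]{KS} Let $\cK$ be the category of $\R$-constructible complexes that vanish outside a compact set and whose microsupport at infinity lies in $J^1\R^N$. It is preserved by standard truncation, by the Heisenberg group and $\Sp$, and by flows of $f(\xi)$ with $f$ analytic. Let $G$ be in $\cK$ or a Legendrian sheaf, and let $\rho$ be closed and primitive. Write $E_\rho(G)$ for the integral of $(dt-y\,dx)\wedge\rho$ over a chain bounded by the characteristic cycle of $G$. Then
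\[
E_\rho(\phi G)=E_{\phi^*\rho}(G),\qquad E_{w(x)dx}(G)=\int w(x)\,\chi(G_{x,t})\,dx\,dt.
\]
\end{enumerate}

Let $\cQ$ be the triangulated category of bounded complexes that are limits of objects of $\cK$. By truncation, the approximating objects can be taken in a fixed range of degrees. Every object of $\cQ$ is torsion. On each line $\{x\}\times\R$, its cohomology has a barcode with finitely many bars longer than any given $\delta>0$, and this barcode depends continuously on $x$~\cite{CSGO}. By~\ref{S3}, Legendrian sheaves belong to $\cQ$.

\section{Gauges}\label{gauges}

\subsection{Interlacing}
We write a t-structure as $(\cU,\cV)=(D^{\leq0},D^{\geq1})$ and its heart as $\cA$. All our t-structures are invariant under the $T_s$ and lie between two shifts of the standard one. Their truncation functors do not increase $\dist$. A \emph{dense subcategory} is a full triangulated $T$-invariant subcategory of $\cQ$ containing $\cK$.

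\begin{dfn}
A \emph{gauge} $a$ is a t-structure $(\cU_a,\cV_a)$ with a $T$-invariant function $\ell_a:\cA_a\to[0,\infty]$, additive on short exact sequences, such that
\[
\ell_a^\delta(A):=\ell_a\big(\im(\tau_\delta:A\to T_\delta A)\big)
\]
is finite for $\delta>0$ and tends to $\ell_a(A)$ as $\delta\to0$. Set $|G|_a=\sum_j\ell_a(H^j_aG)$. We call $G$ \emph{finite} for $a$ if $|G|_a<\infty$, and then set $\chi_a(G)=\sum_j(-1)^j\ell_a(H_a^jG)$. The gauge is \emph{faithful} if $|G|_a=0$ implies $G=0$. It is \emph{homogeneous} if it is invariant under the Heisenberg group.
\end{dfn}

Gauges live on $\cQ$ unless stated otherwise. The function $|\cdot|_a$ is subadditive on triangles, and $\chi_a$ is additive. If $\dist(A,A')<\delta/2$ in $\cA_a$, then the image of $\tau_\delta$ on $A$ is a subquotient of a translate of $A'$. So each $\ell_a(H^j_a\,\cdot\,)$ is lower semicontinuous. For finite $G$,
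\begin{equation}\label{cone}
|\Cone\tau_\delta|_a=2\sum_j(\ell_a-\ell_a^\delta)(H_a^jG)\longrightarrow0\quad\text{as }\delta\to0.
\end{equation}
The \emph{standard gauge} $o$ is the standard t-structure with $\ell_o(A)=\int\dim A_{x,t}\,dx\,dt$. It is homogeneous, and it is faithful by continuity of barcodes.

\begin{lemma}\label{extend}
For any t-structure on a dense subcategory, $\cU$ and $\cV$ are closed under limits within that subcategory. A gauge on a dense subcategory extends uniquely to $\cQ$.
\end{lemma}
\begin{proof}
Let $A,B$ be limits of objects of $\cU,\cV$ respectively. For $j\geq0$, every morphism $A\to T_sB[-j]$ is killed by every $\tau_\delta$. Since $A$ is the colimit of the $T_{-\delta}A$, the Milnor sequence gives $\Hom(A,B)=0$. This proves the first claim. Any $G\in\cQ$ is the colimit of a sequence in $\cK$ as in~\ref{S1}, in a fixed range of degrees. The colimit of the truncation triangles shows that the closures of $\cU$ and $\cV$ form a t-structure on $\cQ$.

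For $A$ in its heart, choose $A_i\to A$ in the original heart and set
\[
\ell(A)=\sup_{\delta>0}\liminf_i\ell^\delta(A_i).
\]
We have $\ell^{\delta+2\epsilon}(A')\leq\ell^\delta(A'')$ whenever $\dist(A',A'')<\epsilon$. So this definition is independent of the sequence, is forced, and has the required property of $\ell^\delta$. For an exact sequence $0\to A'\to A\to A''\to0$ in the original heart,
\[
\ell^{2\delta}(A)\leq\ell^\delta(A')+\ell^\delta(A'')\leq\ell^\delta(A).
\]
Every exact sequence in the new heart is a limit of such sequences: approximate the surjection and take the kernel and image. Additivity follows.
\end{proof}

Autoequivalences act on gauges by $\cU_{ga}=g\,\cU_a$ and $|G|_{ga}=|g^{-1}G|_a$. In particular, $\chi_{a[1]}=-\chi_a$. Write $a\leq b$ if $\cU_b\subset\cU_a$, and $a\prec b$ if $a\leq b\leq a[1]$. We say $a$ and $b$ \emph{interlace} if $a\prec b[j]$ for some $j$. If $a\prec b$, objects of $\cA_a$ have $b$-cohomology only in degrees $0$ and $1$. So, for $S\subset G$ in $\cA_a$ with quotient $Q$,
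\begin{equation}\label{subquot}
H^0_bS\text{ is a subobject of }H_b^0G,\qquad H^1_bQ\text{ is a quotient of }H^1_bG.
\end{equation}

\begin{lemma}\label{approx}
Let $a$ and $b$ interlace, and let $\cF$ be a dense subcategory preserved by their truncations.
\begin{enumerate}[label=(\alph*)]
\item\label{apa} The function $|\cdot|_b$ is additive on the truncation triangles of $a$.
\item\label{apb} Every $G\in\cQ$ is a limit of objects $G_i\in\cF$, in a fixed range of degrees, with $|G_i|_a\leq|G|_a$ and $|G_i|_b\leq|G|_b$.
\item\label{apc} Let $e$ be a gauge with $|\cdot|_e\leq C(|\cdot|_a+|\cdot|_b)$ on $\cF$. Then the same holds on $\cQ$. If $G$ is finite for $a$ and $b$, then $\chi_e(G_i)\to\chi_e(G)$.
\item\label{apd} Suppose $e$ interlaces $a$ and $b$, its truncations preserve $\cF$, the objects of $\cF$ are finite for all three, and $\chi_e=\mu\chi_a+\mu'\chi_b$ on $\cF$. Then $|\cdot|_e\leq|\mu||\cdot|_a+|\mu'||\cdot|_b$ on objects finite for $a$ and $b$, and the identity holds for all such objects.
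\end{enumerate}
\end{lemma}
\begin{proof}
We may assume $a\prec b$. If $G'\in\cU_a$ and $G''\in\cV_a$, then $H^j_bG'=0$ for $j>1$ and $H_b^jG''=0$ for $j<1$. So the connecting maps vanish, which proves~\ref{apa}.

Every object is filtered by shifts of objects of $\cA_a\cap\cA_b$ and of $\cA_b\cap\cA_{a[1]}$. Approximations of the pieces can be glued by taking cones. So, by~\ref{apa} and symmetry, it suffices to prove~\ref{apb} for $G\in\cA_a\cap\cA_b$. This class is closed under quotients in $\cA_a$ and under subobjects in $\cA_b$. By truncation, it contains an object of $\cF$ within $\epsilon$ of $G$. Let $I$ be the image in $\cA_a$ of $\tau_{3\epsilon}$ on this object. Then $I\in\cA_a\cap\cA_b$ and $\ell_a(I)\leq\ell_a(G)$. Let $I'$ be the image in $\cA_b$ of $\tau_{C\epsilon}$ on $I$, with $C$ a large constant. Then $\ell_b(I')\leq\ell_b(G)$. Both $I'$ and the kernel of $I\to I'$ lie in $\cA_a$, so $\ell_a(I')\leq\ell_a(I)$. Finally, $\dist(I',G)=O(\epsilon)$.

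The inequality in~\ref{apc} follows by semicontinuity. By~\ref{apb} and~\eqref{cone}, the cone of $\tau_\delta$ on $G_i$ is small for $a$ and $b$ when $\delta$ is small and $i$ is large. So it is small for $e$. Since $\ell_e^\delta(H^j_eG_i)\leq\ell_e(H_e^jG)$ for large $i$, we get $\ell_e(H^j_eG_i)\to\ell_e(H^j_eG)$.

For~\ref{apd}, filter an object of $\cF$ by pieces that lie in a shift of each of the three hearts. On these pieces $|\cdot|=|\chi|$. Now use~\ref{apa} and~\ref{apc}.
\end{proof}

\begin{lemma}\label{unique}
Suppose $e\leq e'[1]$ and $e'\leq e[1]$. Let $\cF$ be a dense subcategory of objects finite for both, preserved by both truncations, on which $\chi_e=\chi_{e'}$. Then $|\cdot|_e=|\cdot|_{e'}$ on $\cF$. If $e$ is faithful, then $e=e'$.
\end{lemma}
\begin{proof}
An object $A\in\cF\cap\cA_e$ has $e'$-cohomology in degrees $-1,0,1$. The truncation triangles show that its parts in degrees $\pm1$ lie in $\cA_e$. On them $\chi_e\geq0\geq\chi_{e'}$, so they have length zero for both gauges. Hence $|A|_{e'}=|A|_e$, and $A\in\cA_{e'}$ if $e$ is faithful. The claims follow by subadditivity, symmetry and Lemma~\ref{extend}.
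\end{proof}

\subsection{Homogeneous gauges}
Let $R^j_s\in\Sp$ be the flow of $|z_j|^2/2$, which multiplies $z_j$ by $e^{is}$. Set $R_s=\prod_jR^j_s$ and $F_j=R^j_{\pi/2}$. Then $F_j^2$ acts by a reflection of $\R^N$ followed by the shift $[1]$. So $F_j^2o=o[1]$.

\begin{lemma}\label{convex}
Let $f$ be smooth and convex, let $\xi$ be linear, and let $g=\phi_{f(\xi)}$. For $G\in\cQ$, the object $gG$ is a limit of cones of morphisms between finite sums of Heisenberg translates of $G$. Consequently, every homogeneous gauge $a$ satisfies $a\prec ga$, and $a\leq R^j_sa$ for $s\geq0$.
\end{lemma}
\begin{proof}
We may take $\xi=x_1$. Write $G_u$ for the image of $G$ under $t\mapsto t+u(x_1)$. Let $l_1,\dots,l_k$ be the tangent lines of $f$ at an increasing sequence of points. For each $x_1$, the sequence $l_j(x_1)$ is unimodal. So there is a triangle
\[
\bigoplus_j G_{\min(l_j,l_{j+1})}\longrightarrow\bigoplus_jG_{l_j}\longrightarrow G_{\max_jl_j}.
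\]
Each $G_{l_j}$ is a Heisenberg translate of $G$. Let the points become sufficiently dense in larger and larger intervals. Then the last term tends to $gG$, and the distance from $G_{\min(l_j,l_{j+1})}$ to $G_{l_j}$ tends to zero uniformly in $j$. This proves the first claim. By Lemma~\ref{extend}, we obtain $g\,\cU_a\subset\cU_a$ and $g\cV_a\subset\cV_a[1]$, which means $a\prec ga$. A small positive rotation is a product of three flows of positive multiples of $x_j^2$ and $y_j^2$.
\end{proof}

In particular, if $F_j^2a=a[1]$, then the gauges $R^j_sa$ interlace one another, and $a\prec F_ja$.

\begin{lemma}\label{hull}
Let $\xi$ be an affine function. If a t-structure on a dense subcategory is invariant under the flow of $\xi$, its truncations preserve the condition $\supp G\subset\{|\xi|\leq R\}$. In particular, homogeneous t-structures preserve the condition of being supported in a given closed ball.
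\end{lemma}
\begin{proof}
It suffices to show that the condition is equivalent to $\dist(G,\phi_{\epsilon\xi}G)\leq R\epsilon$ for all $\epsilon>0$. We may take $\xi=x_1$, and then necessity is clear. Conversely, the barcode of $G$ at $x$ is within bottleneck distance $R\epsilon$ of its translate by $\epsilon x_1$. For small $\epsilon$, a longest bar must be matched with its own translate. So the barcode is empty when $|x_1|>R$.
\end{proof}

\subsection{The sum of two gauges}

\begin{lemma}\label{compact}
Let $S_i\to G\to Q_i$ be triangles of $R$-Lipschitz objects of $\cQ$ in a fixed range of degrees. Assume that $|G|_o<\infty$, that $|S_i|_o$ is bounded, and that $\Hom(S_i,T_sQ_i[-1])=0$ for all $s$. Then a subsequence of the morphisms $S_i\to G$ converges to a morphism $S\to G$, with $S\in\cQ$ an $R$-Lipschitz object.
\end{lemma}
\begin{proof}
Fix $\delta>0$. By Fatou's lemma, there is a grid $\Gamma$ of mesh $\delta$ on which the total dimensions of $G$ and of a subsequence of the $S_i$ are bounded. Consider the finite union of closed cells on which $S_i^\Gamma$ or $G^\Gamma$ is nonzero. Split $S_i^\Gamma=S_i'\oplus S_i''$, where $S_i''$ lives on the connected components on which $G^\Gamma$ vanishes. Then $S_i''$ is a summand of both $S_i^\Gamma$ and $Q_i^\Gamma[-1]$. By hypothesis, every morphism $S_i^\Gamma\to Q_i^\Gamma[-1]$ is killed by $\tau_{C\delta}$. So $S_i''$ is $C\delta$-torsion.

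The $S_i'$ have bounded dimension and live on a fixed finite set of cells. Since $\Bbbk$ is finite, the morphisms $S_i'\to G^\Gamma$ fall into finitely many isomorphism classes. Thus, along a subsequence, the $S_i$ are $C\delta$-interleaved over $G$. A diagonal argument and~\ref{S1} complete the proof.
\end{proof}

\begin{prop}\label{sum}
Let $a,b,c$ be homogeneous gauges with $a\prec b$ and $a\prec c$, such that $a$ and $b$ are faithful. Assume that the objects of $\cK$ are finite for all three, and that $|\cdot|_o\leq C(|\cdot|_a+|\cdot|_b+|\cdot|_c)$. Let $\cF$ consist of the Lipschitz objects finite for $a,b,c$. Then there is a homogeneous gauge $b+c$, with $a\prec b+c$, that has the following properties.
\begin{enumerate}[label=(\alph*)]
\item\label{suma} Its truncations preserve $\cF$, and on $\cF$ we have
\[
\chi_{b+c}=\chi_b+\chi_c,\qquad|\cdot|_{b+c}\leq|\cdot|_b+|\cdot|_c.
\]
An object of $\cF\cap\cA_a$ lies in $\cU_{b+c}$ if and only if $\chi_b+\chi_c\geq0$ on all its quotients in $\cF\cap\cA_a$.
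\item\label{sumb} Let $e$ be homogeneous. If $e\geq b,c$, then $e\geq b+c$. If $e\leq b,c$, then $e\leq b+c$.
\end{enumerate}
\end{prop}
We call $b+c$ the sum of $b$ and $c$ \emph{over} $a$.

\begin{proof}
Let $\cF_R\subset\cF$ consist of the $R$-Lipschitz objects. By Lemmas~\ref{approx}\ref{apa} and~\ref{hull}, the truncations of $a$ preserve $\cF_R$. Write $\chi=\chi_b+\chi_c$, and fix $G\in\cF_R\cap\cA_a$. We maximize $\chi(S)$ over subobjects $S\subset G$ in $\cF_R\cap\cA_a$. We have $\chi_b(S)=\ell_b(H^0_bS)-\ell_b(H^1_bS)$, and similarly for $c$. By~\eqref{subquot}, $\chi$ is bounded above, and a maximizing sequence is bounded for $a,b,c$. So it is bounded for $o$. By Lemma~\ref{compact}, a subsequence converges to a subobject of $G$.

The functions $\ell_b(H^1_bS)$ and $\ell_b(H_b^0G/H^0_bS)$ are lower semicontinuous in $S$. Hence $\chi$ is upper semicontinuous, and the limit is a maximizer. Similarly, $\ell_a(S)$ is continuous, since $\ell_a(S)$ and $\ell_a(G/S)$ are both lower semicontinuous. So there is a maximizer $S$ of largest length. Then $\chi\geq0$ on quotients of $S$. Since $a$ is faithful, $\chi<0$ on nonzero subobjects of $G/S$. These two conditions therefore define a torsion pair in $\cF_R\cap\cA_a$.

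Tilting~\cite{HRS} gives a t-structure on $\cF_R$ invariant under translations in $x$, which are the flows of the $y_j$. The proof of Lemma~\ref{hull} shows that its truncations preserve $\cF_{R'}$ for $R'<R$. So the maximizer does not depend on $R$, and we obtain a homogeneous t-structure on $\cF$. On its heart, $\chi\geq0$, and we take $\chi$ as the length. The inequality in~\ref{suma} follows from~\eqref{subquot}. Applying it to $\Cone\tau_\delta$ and using~\eqref{cone} shows that we have a gauge on $\cF$. Extend it by Lemma~\ref{extend}.

For~\ref{sumb}, let $e\geq b,c$. By density, it suffices to show that $\Hom(A,B)=0$ for compactly supported $A\in\cU_e$ and $B\in\cF\cap\cV_{b+c}$. A morphism $A\to B$ is determined by the induced morphism $H^0_aA\to H^0_aB$. Its image $I$ is Lipschitz and lies in $\cU_b\cap\cU_c$. Since $I\subset H^0_aB$, it is finite for $a,b,c$ by~\eqref{subquot}. So $\chi(I)\geq0$, which forces $I=0$. If $e\leq b,c$, the dual argument produces $I\in\cF\cap\cA_a\cap\cV_b\cap\cV_c$ with $0\leq\chi(I)=-|I|_b-|I|_c$. Then $I=0$ because $b$ is faithful.
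\end{proof}

The functor $F_j^2$ preserves Lipschitz objects. So, if it acts as the shift $[1]$ on $a,b,c$, then it also does so on $b+c$.

\section{The flat volume form}\label{flat}

\subsection{Induction on the coordinates}
For $I\subset\{1,\dots,N\}$, write $F_I=\prod_{j\in I}F_j$. Set
\[
n_k(G)=\sum_{I\subset\{1,\dots,k\}}|G|_{F_Io},\qquad Z^k(G)=\sum_{I\subset\{1,\dots,k\}}i^{|I|}\chi_{F_Io}(G).
\]
Let $\cF^k$ consist of the compactly supported objects with $n_k<\infty$. By~\ref{S5}, we have $Z^N=E_{dz}$ on $\cK$.

\begin{prop}\label{induction}
For $1\leq k\leq N$, there is a faithful homogeneous gauge $q_k$ with $F_j^2q_k=q_k[1]$ for all $j$, such that the following hold with $q_k'=F_kq_k$.
\begin{enumerate}[label=(\alph*)]
\item\label{ina} $q_1=o$ and $q_{k-1}\prec q_k$.
\item\label{inb} The truncations of $q_k$ preserve $\cF^k$. On $\cF^k$, we have $|\cdot|_{q_k}+|\cdot|_{q'_k}\leq Cn_k$ and $\chi_{q_k}+i\chi_{q_k'}=(-i)^{k-1}Z^k$.
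\item\label{inc} On $\cQ$, we have $n_k\leq C(|\cdot|_{q_k}+|\cdot|_{q_k'})$.
\end{enumerate}
\end{prop}
\begin{proof}
For $k=1$ this follows from Lemma~\ref{approx}\ref{apa}. Given $q_k$, set
\[
a=q_k,\qquad b=F_{k+1}a,\qquad c=F_ka,\qquad d=F_kF_{k+1}a.
\]
By Lemma~\ref{convex}, we have $a\prec b\prec d$ and $a\prec c\prec d$. Let $q=q_{k+1}$ be the sum of $b$ and $c$ over $a$, and let $q'=F_{k+1}q$. Then $q\prec q'$. Proposition~\ref{sum}\ref{sumb} gives $q\prec d$, and applying $F_{k+1}$ gives $c\prec q'$.

The category $\cF=\cF^{k+1}$ consists of the compactly supported objects finite for $a,b,c,d$. It is invariant under $F_k$ and $F_{k+1}$. The truncations of $q$ preserve it, by Proposition~\ref{sum}\ref{suma} and because $q$ interlaces $d$. On $\cF$ we have
\[
\chi_q=\chi_b+\chi_c,\qquad\chi_{q'}=\chi_d-\chi_a,
\]
and~\ref{inb} follows.

The gauges $F_kq$ and $q'$ both lie between $c$ and $c[1]$, and have the same $\chi$ on $\cF$. By Lemma~\ref{unique}, their lengths agree on $\cF$. Hence $\tilde q=F_kq'[-1]$ satisfies $|\cdot|_{\tilde q}=|\cdot|_q$ on $\cF$. Moreover, $\tilde q$ interlaces $d$, and $\chi_{\tilde q}=\chi_b+\chi_c$ on all compactly supported objects finite for $b,c,d$.

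The main point is the inequality
\begin{equation}\label{down}
|G|_a\leq|G|_q+2|G|_{q'},\qquad G\in\cF.
\end{equation}
By Lemma~\ref{approx}\ref{apa}, we may assume $G\in\cA_q$. Form the following sums over $a$:
\[
c_+=c+a,\qquad c_-=c+a[1],\qquad q_\pm=b+c_\pm.
\]
By Lemma~\ref{approx}\ref{apd}, the pair $a,c_\pm$ bounds $c$, so $q_\pm$ is defined and has the same category of finite objects in Proposition~\ref{sum} as $q$. Set $d_\pm=F_{k+1}c_\pm$. Proposition~\ref{sum} gives
\[
a\leq q_+\leq q\leq q_-\leq a[1],\qquad b\leq d_+\leq d\leq d_-\leq b[1],\qquad q_\pm\prec d_\pm,
\]
with $\chi_{q_\pm}=\chi_q\pm\chi_a$ and $\chi_{d_\pm}=\chi_d\pm\chi_b$.

Truncate $G$ by $q_-$, $a[1]$ and $q_+[1]$. We obtain four pieces in $\cA_q$, each finite for $a,b,c$. One middle piece lies in $\cA_a\cap\cA_{q_-}$ and the other in $\cA_a[1]\cap\cA_{q_+}$. So $|\cdot|_a\leq|\cdot|_q$ on both. The outer pieces are a quotient $J$ and a subobject $I[1]$ of $G$, where
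\[
J\in\cU_q\cap\cV_{q_-},\qquad I\in\cU_{q_+}\cap\cV_q.
\]
They are finite for $d_-$ and $d_+$ respectively, by interlacing. So they are finite for $d$ and belong to $\cF$. Both $I$ and $J$ lie in $\cA_a$. Since $\chi_a=\chi_d-\chi_{q'}$, applying~\eqref{subquot} to $q\prec q'$ gives
\[
|J|_a\leq\chi_d(J)+|G|_{q'},\qquad|I|_a\leq\chi_d(I)+|G|_{q'}.
\]

Let $J_1\in\cU_d$ be the truncation of $J$, and let $I_1\in\cV_{d[-1]}$ be the truncation of $I$. The remaining parts lie in $\cA_d[-1]$, so $\chi_d(J)\leq\chi_d(J_1)$ and $\chi_d(I)\leq\chi_d(I_1)$. The objects $J_1,I_1$ are finite for $b,c,d$. The order relations above give
\[
J_1\in\cA_{d_-}[-1]\cap\cA_c,\qquad I_1\in\cA_{d_+}[-1]\cap\cA_c[-1].
\]
Therefore
\begin{align*}
\chi_d(J_1)&\leq\chi_b(J_1)\leq\chi_{\tilde q}(J_1)\leq|J|_{\tilde q}=|J|_q,\\
\chi_d(I_1)&\leq-\chi_b(I_1)\leq-\chi_{\tilde q}(I_1)\leq|I|_{\tilde q}=|I|_q.
\end{align*}
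Adding the four estimates proves~\eqref{down}.

Applying $F_{k+1}$ and $F_k$ gives similar bounds for $b,c,d$ on $\cF$. So~\ref{inc} holds on $\cF$, and on $\cQ$ by Lemma~\ref{approx}\ref{apc}. Finally, the objects with $|G|_q=0$ form a closed triangulated subcategory invariant under the Heisenberg group. By Lemma~\ref{convex}, it is invariant under $F_{k+1}$. So $|G|_q=0$ implies $|G|_{q'}=0$, and then $G=0$ by~\ref{inc}.
\end{proof}

\subsection{Stability structures}
Let $\cM\subset\cQ$ consist of the objects finite for $q_N$ and $q_N'$. It contains $\cF^N$, and hence all Legendrian sheaves.

\begin{dfn}
A \emph{stability structure} $\sigma$ consists of t-structures $(\cU^\theta,\cV^\theta)$ on $\cM$, for $\theta\in\R$, and an additive $T$-invariant \emph{charge} $Z$ with values in $\C$. We require that $\cU^\theta$ decreases with $\theta$ and that $\cU^{\theta+\pi}=\cU^\theta[1]$. Writing $\cP[\alpha,\beta]=\cU^\alpha\cap\cV^\beta$, we also require that if $0\neq G\in\cP[\alpha,\beta]$ and $\beta-\alpha<\pi$, then $Z(G)$ is nonzero and has argument in $[\alpha,\beta]$. Objects of $\cP[\alpha,\beta]$ are said to have \emph{phases} in $[\alpha,\beta]$.
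\end{dfn}

The function $\imaginary(e^{-i\theta}Z)$ is nonnegative on the heart $\cP[\theta,\theta+\pi]$. Let $|G|_\theta$ be the sum of its values on the cohomology objects of $G$. Define the \emph{mass} by
\[
m_\sigma(G)=\frac12\int_0^\pi|G|_\theta\,d\theta.
\]
Mass is subadditive on triangles, and additive on direct sums and truncation triangles. By Cauchy's formula for the length of a convex curve, it is the limit of $\sum|Z(G_j)|$, where the $G_j$ are the pieces of $G$ for finer and finer partitions of the phase. Thus $|Z(G)|\leq m_\sigma(G)$, and
\begin{gather}
|G|_\theta\leq m_\sigma(G)\leq\frac{|G|_\theta+|G|_{\theta'}}{|\sin(\theta-\theta')|},\label{twophases}\\
\cos\gamma\cdot m_\sigma(G)\leq\real(e^{-i\theta}Z(G))\quad\text{if }G\in\cP[\theta-\gamma,\theta+\gamma],\ \gamma<\pi/2.\label{window}
\end{gather}
An autoequivalence $g$ \emph{moves phases by at most $\epsilon$} if $g\cP[\alpha,\beta]\subset\cP[\alpha-\epsilon,\beta+\epsilon]$ for all $\alpha<\beta$. The same then holds for $g^{-1}$.

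\begin{prop}\label{flatstab}
There is a stability structure $\sigma_0$ with charge $Z_0=Z^N$ whose t-structures are restrictions of homogeneous gauges $q^\theta$. The rotation $R_s$ adds $Ns$ to phases. Objects of $\cM$ in the standard heart have phases in $[-N\pi/2,N\pi/2]$.
\end{prop}
\begin{proof}
Let $e=F_Io$. By~\ref{S5}, on $\cK$ we have $\chi_{R^j_se}=\cos s\,\chi_e+\sin s\,\chi_{F_je}$. By Lemma~\ref{approx}\ref{apd}, the rotation $R^j_s$ preserves $\cF^N$ and multiplies $Z^N$ by $e^{is}$. So Lemma~\ref{unique} shows that $R^j_sq_N$ is independent of $j$, first for $0\leq s\leq\pi$ and then for all $s$. Denote it by $q^{\theta_0+s}$, where $\theta_0=(N-2)\pi/2$. These gauges are faithful and increase with $s$, and $q^{\theta+\pi}=q^\theta[1]$. We have $\chi_{q^\theta}=\imaginary(e^{-i\theta}Z^N)$ on $\cF^N$, and so on $\cM$ by Lemma~\ref{approx}. The last claim follows from $o\leq q_N\leq o[N-1]$.
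\end{proof}

We write $m$ for the mass of $\sigma_0$, and set $m=\infty$ outside $\cM$. By Lemma~\ref{approx}\ref{apd}, it is comparable on $\cQ$ to $|\cdot|_{q^\theta}+|\cdot|_{q^{\theta'}}$ whenever $\theta-\theta'\notin\pi\mathbb{Z}$. It is lower semicontinuous, and $n_N\leq Cm$.

\subsection{The effect of Hamiltonian flows}
For a compactly supported Hamiltonian $H$, set $\|H\|=\int|k|^2|\hat H(k)|\,dk$. If $H$ depends on time, take the supremum over time.

\begin{prop}\label{flows}\mbox{}
\begin{enumerate}[label=(\alph*)]
\item\label{fla} The group $\Sp$ preserves $\cM$. An element $g$ near the identity moves phases by $O(|g-1|)$, and multiplies mass by $1+O(|g-1|)$.
\item\label{flb} For $G\in\cM$ there is a linear functional $\rho\mapsto E_\rho(G)$ on constant primitive forms such that $\chi_o(gG)=E_{g^*dx}(G)$ for all $g\in\Sp$. In particular, $Z_0=E_{dz}$.
\item\label{flc} The group $SU(N)$ preserves $\sigma_0$.
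\item\label{fld} Compactly supported Hamiltonian flows preserve $\cM$. If $\|H\|\leq1$, then $\phi_H$ moves phases by at most $C\|H\|$, and
\[
m(\phi_HG)\leq(1+C\|H\|)m(G),\qquad|Z_0(\phi_HG)-Z_0(G)|\leq C\|H\|m(G).
\]
\end{enumerate}
\end{prop}
\begin{proof}
Let $g^s$ be the flow of $f(\xi)$, where $|\xi|=1$ and $f$ is analytic with $0\leq f''\leq1$. Let $h^s$ be the flow of $\xi^2/2$. Both $f$ and $\xi^2/2-f$ are convex, so Lemma~\ref{convex} gives $q^\theta\leq g^sq^\theta\leq h^sq^\theta$ for $s\geq0$. For small $s>0$, the map $h^{-s}R_{2s}$ is the flow of a positive definite quadratic Hamiltonian. By Williamson's theorem, it is conjugate to a product of positive rotations $R^j_{s_j}$. So $h^sq^\theta\leq R_{2s}q^\theta=q^{\theta+2Ns}$. Fix a small $s_0$ with $2Ns_0<\pi/8$. We have shown that $g^s$ moves phases by at most $2N|s|$ for $|s|\leq s_0$.

Let $\cF$ consist of those $G\in\cF^N$ with $g^{\pm s_0}G\in\cF^N$. The gauges $g^{\pm s_0}q^{\theta+\pi/4}$ and $g^{\pm s_0}q^{\theta+3\pi/4}$ interlace $q^\theta$. So the truncations of $q^\theta$ preserve $\cF$. The differential of $g^s$ is the identity plus $s$ times a map of rank one. So $(g^s)^*\rho$ is affine in $s$ for constant $\rho$, and $\chi_{F_Io}(g^sG)$ is affine in $s$ for $G\in\cK$. The gauges $g^sF_Io$ interlace one another. By Lemma~\ref{approx}\ref{apd}, for $G\in\cF$ and $|s|\leq s_0$, the object $g^sG$ lies in $\cF^N$ and $\chi_{F_Io}(g^sG)$ is affine in $s$.

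Suppose $G\in\cF$ has phases in an interval of length $\pi/4$. Then the affine function $Z_0(g^sG)$ stays in a sector of angle $\pi/2$ for $|s|\leq s_0$. Hence
\begin{equation}\label{harnack}
|Z_0(g^sG)-Z_0(G)|\leq C|s||Z_0(G)|.
\end{equation}
By~\eqref{window} and subadditivity, $m(g^sG)\leq Cm(G)$ on $\cF$. By Lemma~\ref{approx}\ref{apc}, this bound and the affine dependence on $s$ extend to $\cM$. So~\eqref{harnack} holds on $\cM$ too. Cutting $G$ into phase intervals of length $|s|$ now gives
\begin{equation}\label{shear}
m(g^sG)\leq(1+C|s|)m(G).
\end{equation}
Quadratic Hamiltonians of the form $\xi^2$ span the Lie algebra of $\Sp$, so~\ref{fla} follows.

For a symmetric matrix $A$, let $g_A$ be the flow of $\langle Ay,y\rangle/2$. The function $\chi_o(g_AG)$ is affine along every rank one direction. The functions with this property form a $GL_N$ invariant space of polynomials. The highest weight vectors among polynomials on symmetric matrices are the products of leading principal minors. Such a product is affine in $A_{11}$ only if it has at most one factor. So $\chi_o(g_AG)$ is a linear combination of minors of $A$, that is, a linear function of $g_A^*dx$. Linear maps preserving the fibers of $x$ rescale $\chi_o$ and $dx$ by the same factor. Thus~\ref{flb} holds for $g$ near the identity. Locally, $\Sp$ is parametrized by products of flows of Hamiltonians $\xi^2$, and both sides are polynomial in these coordinates. So~\ref{flb} holds everywhere. Part~\ref{flc} follows from~\ref{fla},~\ref{flb} and Lemma~\ref{unique}.

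For~\ref{fld}, approximate $H$ in $C^1_{loc}$ by finite sums $\sum a_j\cos(k_j\cdot z+b_j)$ with $\sum|a_j||k_j|^2\leq C\|H\|$. Each term is a difference of convex analytic functions of a unit linear function, with second derivatives at most $2|a_j||k_j|^2$. By the Trotter product formula and~\ref{S2}, the object $\phi_HG$ is a limit of images of $G$ under products of maps $g^s$ with $\sum|s|\leq C\|H\|$. This holds first for compactly supported $G$, and then for all $G$ by density. The bounds on phases and mass pass to the limit. Applying them to $\phi_H$ and its inverse gives the bound on $Z_0$ when the phases of $G$ lie in an interval of length $\|H\|$. The general case follows by additivity.
\end{proof}

\section{Variable volume forms}\label{variable}

\subsection{Adapted stability structures}
A \emph{volume field} is a closed form on $\R^{2N}$, periodic under a lattice $L\mathbb{Z}^{2N}$, whose value at each point $z$ is
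\[
\Omega(z)=e^{\zeta(z)}(g_z^{-1})^*dz.
\]
Here $\zeta(z)\in\C$ and the positive symmetric symplectic matrix $g_z$ are smooth and periodic in $z$. In particular, $\Omega$ is primitive. The \emph{frozen} stability structure $\sigma_z$ has $\cU^\theta=g_z\,\cU_{q^{\theta-\imaginary\zeta(z)}}$ and charge $E_{\Omega(z)}$. Denote its mass by $m_z$.

Expand $\Omega=\sum_ke^{ik\cdot z}\Omega_k$. Each $\Omega_k$ is primitive, and $(k\cdot dz)\wedge\Omega_k=0$. Choose unitary coordinates in which $k\cdot z=|k|x_1$. For $k\neq0$, the form $\Omega_k$ is then the product of $dx_1$ with a primitive form in $z_2,\dots,z_N$. Such forms are spanned by a fixed finite set of unitary images of $dx_2\wedge\dots\wedge dx_N$. So we can write
\[
\Omega=\sum_{k,j}c_{kj}\,U_{kj}^*\big(e^{i|k|x_1}dx\big),
\]
where the $U_{kj}$ are fixed lifts to $\Sp$ of unitary maps, chosen from a compact set, and the $c_{kj}$ are linear in $\Omega_k$ with $\sum_j|c_{kj}|\leq C|\Omega_k|$. For $G\in\cM$, define
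\[
Z_\Omega(G)=\sum_{k,j}c_{kj}\int e^{i|k|x_1}\chi\big((U_{kj}G)_{x,t}\big)\,dx\,dt.
\]
This is additive in $G$ and linear in $\Omega$, and it equals $E_\Omega$ on Legendrian sheaves. Set $\|\Omega\|=\sum(1+|k|)|\Omega_k|$. By Proposition~\ref{flows}, we have $|Z_\Omega|\leq C\|\Omega\|m$, and
\begin{equation}\label{freeze}
|Z_\Omega(G)-E_{\Omega(z)}(G)|\leq Cr\|\Omega\|m(G)\quad\text{if }\supp G\subset B(z,r).
\end{equation}
All balls are closed.

Call a compactly supported Hamiltonian $H\geq0$ \emph{$r$-small} if it is a finite sum of functions $H_j$ with disjoint supports and $\sum\|H_j\|\leq r$, where $\supp H_j$ is a finite disjoint union of compact sets, each contained in a lattice translate of one ball $B(z_j,r)$. By~\ref{S2}, the cone of $G\to\phi_HG$ is then the direct sum of the cones $D_j$ of $G\to\phi_{H_j}G$. Each $D_j$ is in turn a direct sum of objects of $\cM$ supported in the translates of $B(z_j,r)$. Proposition~\ref{flows}\ref{fld} gives $\sum m(D_j)\leq Cm(G)$ and $|E_{\Omega(z_j)}(D_j)|\leq C_\Omega\|H_j\|m(G)$. So~\eqref{freeze} implies
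\begin{equation}\label{smallflow}
|Z_\Omega(\phi_HG)-Z_\Omega(G)|\leq C_\Omega\,r\,m(G).
\end{equation}

\begin{dfn}
A stability structure $\sigma$ with charge $Z_\Omega$ is \emph{adapted} to $\Omega$ if $m_\sigma$ is comparable to $m$, and for every $\epsilon>0$ there is $r>0$ such that the following hold.
\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} Flows of $r$-small Hamiltonians move $\sigma$-phases by at most $\epsilon$.
\item\label{A2} If an object supported in a ball $B(z,r)$ has phases in $[\alpha,\beta]$ for one of $\sigma,\sigma_z$, then it has phases in $[\alpha-\epsilon,\beta+\epsilon]$ for the other.
\end{enumerate}
\end{dfn}

\subsection{Mass estimates}

\begin{lemma}\label{tiny}
If $\sigma$ is adapted and $r$ is small enough, then $\frac14m_z\leq m_\sigma\leq4m_z$ on objects supported in $B(z,r)$.
\end{lemma}
\begin{proof}
Truncate $G$ by $\sigma_z$ at the multiples of $\pi/2$. By Lemma~\ref{hull}, the pieces $G_j$ are supported in the same ball. By~\ref{A2},~\eqref{window} and~\eqref{freeze}, the ratio of $m_\sigma(G_j)$ to $m_z(G_j)$ lies between $1/2$ and $2$. For $\theta=\pm\pi/4$, the connecting maps in the $\sigma$-cohomology at $\theta$ vanish by~\ref{A2}. So $|G|_\theta=\sum|G_j|_\theta$, and~\eqref{twophases} gives $m_\sigma(G)\leq\sum m_\sigma(G_j)\leq2m_\sigma(G)$.
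\end{proof}

We shall use the following fragmentation. Given $r$, choose a periodic partition of unity $\kappa_1,\dots,\kappa_K$, with $K=4^N$, such that each $\kappa_i$ is supported in a disjoint union of cubes of diameter less than $r$. Fix a cutoff function $\eta$ equal to $1$ on the unit ball. For sufficiently small $\delta$, the Hamiltonians $H_i=\delta\,\eta(z/M)\kappa_i$ are $r$-small for all $M\geq1$. Set $\psi_i=\phi_{H_i}\circ\dots\circ\phi_{H_1}$ and
\[
c_M:G\to\psi_KG.
\]
The continuation morphism $c_M$ has two properties.
\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} Its cone is filtered by the $K$ cones of $\psi_{i-1}G\to\psi_iG$. Each of these is a finite direct sum of objects supported in balls of radius $r$.
\item\label{F2} If $G$ is compactly supported and $M$ is large, then $c_M$ factors through $\tau_{\delta/2}$.
\end{enumerate}
For~\ref{F2}, run the $K$ flows simultaneously. The Hamiltonian of the resulting isotopy is $\delta+O(\delta^2)$ on $B(0,M/2)$.

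\begin{lemma}\label{local}
Let $\sigma$ be adapted, and let $\mu\leq Cm$ be the mass of another stability structure. Suppose that for some $r>0$ we have $\mu\leq\Theta m_\sigma$ on all objects supported in a ball of radius $r$. Then $\mu\leq C_N\Theta m_\sigma$ on $\cM$, where $C_N$ depends only on $N$.
\end{lemma}
\begin{proof}
By~\ref{A1} and~\eqref{smallflow}, after shrinking $r$ we have $m_\sigma(\psi_iG)\leq2m_\sigma(G)$ for all $i$ and $G$. So~\ref{F1} gives
\[
\mu(\Cone c_M)\leq4K\Theta\,m_\sigma(G).
\]
Suppose first that $G$ is $\delta/4$-torsion. Approximate $G$ by compactly supported objects. By~\ref{F2} and naturality, $c_M\circ\tau_\epsilon=0$ for any given $\epsilon>0$ once $M$ is large. Then $\tau_\epsilon$ factors through $\Cone(c_M)[-1]$, and so
\[
\mu(G)\leq\mu(\Cone c_M)+\mu(\Cone\tau_\epsilon).
\]
The last term tends to zero with $\epsilon$, by~\eqref{cone}. Hence $\mu(G)\leq4K\Theta m_\sigma(G)$.

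In general, we may assume that $G$ has $\sigma$-phases in an interval of length $\pi/2$, say $[-\pi/4,\pi/4]$. In the heart $\cP[-\pi/2,\pi/2]$, filter $G$ by the images of $T_{-j\delta/4}G\to G$. There are finitely many graded pieces $W_j$. Each is $\delta/4$-torsion and is a quotient of a translate of $G$. So $W_j\in\cP[-\pi/4,\pi/2]$, and~\eqref{window} gives $\sum m_\sigma(W_j)\leq3m_\sigma(G)$.
\end{proof}

\begin{lemma}\label{isoperimetric}
If $m(G_i)\to0$, then $G_i\to0$.
\end{lemma}
\begin{proof}
By Lemma~\ref{approx}\ref{apb}, it suffices to treat compactly supported objects. Fix $r$ and $\delta$ as above. The summands in~\ref{F1} have mass at most $Cm(G)$. After a Heisenberg translation, they are $r$-Lipschitz. If $m(G)$ is small compared with $\epsilon^{N+1}$, each of them vanishes on some grid of mesh $\epsilon$. By~\ref{S3}, the cone of $c_M$ is then $C\epsilon$-torsion, so $\tau_{C\epsilon}$ on $G$ factors through $c_M$. By~\ref{F2}, it factors through $\tau_{\delta/2}$. If $C\epsilon<\delta/2$, iteration shows that it factors through $\tau_s$ for arbitrarily large $s$. So it vanishes.
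\end{proof}

\subsection{Deformation}

\begin{lemma}\label{compare}
Let $\sigma_1,\sigma_2$ be stability structures, and consider a class of objects preserved by the truncations of $\sigma_2$. Suppose that on this class $\cP_2[\alpha,\beta]\subset\cP_1[\alpha-\pi/8,\beta+\pi/8]$ for all $\alpha<\beta$, and $|Z_1-Z_2|\leq\epsilon m_{\sigma_2}$ with $\epsilon<1/100$. Then on this class $\cP_1[\alpha,\beta]\subset\cP_2[\alpha-4\epsilon,\beta+4\epsilon]$.
\end{lemma}
\begin{proof}
Suppose $G\in\cU_1^\alpha$ and $G\notin\cU_2^{\alpha-4\epsilon}$. Choose $\gamma\leq\alpha-4\epsilon$ with $G\in\cU_2^{\gamma-\epsilon}$ and $G\notin\cU_2^\gamma$. Let $A\to G\to B$ be the $\sigma_2$-truncation at $\gamma$. Then $0\neq B\in\cP_2[\gamma-\epsilon,\gamma]$. Both $G$ and $A[1]$ lie in $\cU_1^{\gamma+4\epsilon}$, so $B\in\cP_1[\gamma+4\epsilon,\gamma+\pi/8]$. The arguments of $Z_1(B)$ and $Z_2(B)$ thus differ by at least $4\epsilon$. This contradicts $|Z_1(B)-Z_2(B)|\leq2\epsilon|Z_2(B)|$. The upper bound is dual.
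\end{proof}

\begin{prop}\label{deform}
Let $\Omega_s$, $s\in[0,1]$, be a smooth path of volume fields with a common period lattice, such that $\Omega_0$ is a constant multiple of $dz$. Then there is a stability structure adapted to $\Omega_1$.
\end{prop}
\begin{proof}
Up to a constant factor in the charge and a shift of phases, $\sigma_0$ is adapted to $\Omega_0$. By Lemmas~\ref{tiny} and~\ref{local}, there is a constant $C$, independent of $s$, such that $m\leq Cm_\sigma$ for every $\sigma$ adapted to $\Omega_s$. Set $\epsilon_0=10^{-3}$. We can therefore divide $[0,1]$ into finitely many steps, in each of which the following hold: $\sigma$ is adapted to $\Omega$, the next field $\Omega'$ has charge $Z'$ with $|Z'-Z|\leq\epsilon_0m_\sigma$, and the phases of $\sigma_z$ and $\sigma_z'$ differ by at most $\epsilon_0$. We construct $\sigma'$ adapted to $\Omega'$.

We first define the t-structure at a given phase, which we take to be $0$ to simplify notation. Let $\cA=\cP[-\pi/2,\pi/2]$, $p=\real Z$ and $\chi=\imaginary Z'$. For $D\in\cA$, let $D^+\subset D$ be the part with phases in $[0,\pi/2]$. By~\eqref{twophases},
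\begin{equation}\label{massbound}
m_\sigma(D)\leq p(D)+2\imaginary Z(D^+)-\imaginary Z(D)\leq p(D)+2\chi(D^+)-\chi(D)+3\epsilon_0m_\sigma(D).
\end{equation}
Fix $G\in\cA$. For $S\subset G$ we have $p(S)\leq m_\sigma(G)$ and $\imaginary Z(S^+)\leq m_\sigma(G)$. So the first inequality in~\eqref{massbound} gives $\chi(S)\leq3m_\sigma(G)$.

Choose a maximizing sequence $S_i\subset G$ for $\chi$ along which $p$ has the largest possible limit. Since
\[
\chi(S_i+S_j)+\chi(S_i\cap S_j)=\chi(S_i)+\chi(S_j),
\]
the sums $S_i+S_j$ are also maximizing as $i,j\to\infty$. For $D=(S_i+S_j)/S_i$, it follows that $p(D)\to0$, $\chi(D)\to0$ and $\limsup\chi(D^+)\leq0$. By~\eqref{massbound}, we have $m(D)\to0$. By Lemma~\ref{isoperimetric} and~\ref{S1}, a subsequence of the $S_i$ converges over $G$ to some $S$. By semicontinuity of $m$ and Lemma~\ref{extend}, the limit $S$ is a subobject of $G$ in $\cA$. Moreover, the masses of $(S_i+S)/S_i$ and $(S_i+S)/S$ tend to zero. So $S$ maximizes $\chi$, and has the largest $p$ among maximizers.

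Thus $\chi\geq0$ on quotients of $S$. By~\eqref{massbound}, we have $\chi<0$ on nonzero subobjects of $G/S$. Tilting at this torsion pair defines $(\cU'^0,\cV'^0)$. In the same way we obtain $(\cU'^\theta,\cV'^\theta)$ for every $\theta$. The bound on $Z'-Z$ gives
\[
\cU^{\theta+2\epsilon_0}\subset\cU'^\theta\subset\cU^{\theta-2\epsilon_0}.
\]
Suppose $0\neq B\in\cU'^\alpha\cap\cV'^\beta$ with $|\alpha-\beta|\leq\pi/8$. By construction,
\[
\imaginary(e^{-i\alpha}Z'(B))\geq0>\imaginary(e^{-i\beta}Z'(B)),
\]
and $Z'(B)$ has argument near $\alpha$. Hence $\alpha\leq\arg Z'(B)<\beta$. In particular, if $\beta$ is slightly less than $\alpha$, then the $\cV'^\beta$-truncation of an object of $\cU'^\alpha$ vanishes, because it lies in $\cU'^\alpha$. So $\cU'^\theta$ decreases with $\theta$, and $\sigma'$ is a stability structure. By~\eqref{window}, its mass is comparable to $m_\sigma$.

The flow $\phi$ of an $r$-small Hamiltonian moves $\sigma'$-phases by at most $\pi/8$ when $r$ is small, by~\ref{A1} for $\sigma$. So Lemma~\ref{compare}, applied to $\sigma'$ and $\phi\sigma'$, and~\eqref{smallflow} give~\ref{A1} for $\sigma'$. Next, apply Lemma~\ref{compare} to $\sigma_1=\sigma'$ and $\sigma_2=\sigma'_z$ on the objects supported in $B(z,r)$. Its hypotheses hold by Lemma~\ref{hull},~\eqref{freeze} and~\ref{A2} for $\sigma$. This proves half of~\ref{A2}: given $\epsilon$, for small $r$, bounds on the $\sigma'$-phases of such objects imply bounds on their $\sigma_z'$-phases, up to $\epsilon$.

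For the converse, let $B$ be supported in $B(z,r/2)$ with $\sigma'_z$-phases at most $\beta$, and let $S\in\cU'^{\beta+\epsilon}$. Choose an $r$-small $H$, supported in $B(z,r)$ and equal to a constant $\delta>0$ near $B(z,r/2)$. The cone of $\phi_H^{-1}S\to S$ lies in $\cU'^{\beta+\epsilon}$ and is supported in $B(z,r)$. So its $\sigma_z'$-phases are at least $\beta$, and it has no morphisms to any $T_sB$. Therefore
\[
\Hom(S,T_sB)\longrightarrow\Hom(\phi_H^{-1}S,T_sB)=\Hom(S,T_{s+\delta}B)
\]
is injective for every $s$. This map is composition with $\tau_\delta$, and $B$ is torsion. Hence $\Hom(S,B)=0$, and so $B\in\cV'^{\beta+\epsilon}$. The lower bound is dual.
\end{proof}

\section{Positive Lagrangians}\label{lagrangians}

\subsection{The phase of a Legendrian sheaf}

\begin{lemma}\label{lens}
Let $\sigma$ be adapted to $\Omega$. On the Legendrian of each Legendrian sheaf $G$ there is a real function $\theta_G$, congruent modulo $\pi$ to the argument of $\Omega$, with the following properties. It is continuous, also in families, and $\theta_{G[1]}=\theta_G+\pi$. If $G_s$, $s\in[0,1]$, is a nonnegative isotopy and $\alpha<\theta_{G_s}<\beta$ on the support of its Hamiltonian, then
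\[
\Cone(G_0\to G_1)\in\cP[\alpha,\beta].
\]
\end{lemma}
\begin{proof}
Consider a point of the Legendrian over $z$. Choose $U\in SU(N)$ and $s_1\in\R$ such that $g=R_{-s_1}Ug_z^{-1}$ takes its tangent plane to $\R^N$. Near the corresponding point, $gG$ is microlocally $\Bbbk_{\{t\geq u\}}[j-1]$ for some $u$ and $j$. Set
\[
\theta_G=Ns_1+\imaginary\zeta(z)+j\pi.
\]

Push a small disk around the point by a nonnegative function with small $C^2$ norm, and let $D$ be the cone of the continuation morphism. Its microsupport lies in the two disks. Given $\epsilon>0$, if the disk and the function are small enough, the images of both disks under $R_sg$ are graphs over $\R^N$ for all $|s|\leq\pi/2-\epsilon$. So $R_sgD$ is a shift of a sheaf with stalk $\Bbbk$ between the two fronts. The shift is constant in $s$, and is $[j]$ for $s=0$. By Proposition~\ref{flatstab}, the object $gD[-j]$ has $\sigma_0$-phases in $[-N\epsilon,N\epsilon]$. By Proposition~\ref{flows}\ref{flc} and~\ref{A2}, the $\sigma$-phases of $D$ are as close to $\theta_G$ as we wish. In particular, $\theta_G$ is independent of choices. The same $g$ and $j$ serve for nearby points and nearby Legendrians. So $\theta_G$ is continuous, and the estimate is locally uniform.

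Over a short time interval, a nonnegative isotopy is an increasing path of graphs $j^1u$ over its initial Legendrian. Using a fine partition of unity, replace it by a sequence of small pushes as above. Increasing paths of graphs with given endpoints form a convex set, so the continuation morphism is unchanged. Thus $\Cone(G_0\to G_1)$ is an iterated extension of objects of $\cP[\alpha,\beta]$.
\end{proof}

\subsection{Embedding in affine space}
Write $w=u+iv$ for the coordinates on $\C^\nu$.

\begin{lemma}\label{embed}
Assume \textup{(H)}. There is $N=n+\nu>n$ with the following property. For every compact $Y\subset X\times\C^\nu$ and $\epsilon>0$, there are a volume field $\Omega'$ on $\R^{2N}$ admitting an adapted stability structure, and a symplectic embedding $\iota$ of a neighborhood of $Y$ in $\R^{2N}$, such that
\[
|\iota^*\Omega'-\Omega\wedge dw|<\epsilon\quad\text{on }Y,
\]
and $\iota^*(-y\,dx)-(\lambda-v\,du)$ is exact.
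\end{lemma}
\begin{proof}
Normalize $d^c$ so that $dd^c|z|^2$ is the standard symplectic form. Since $X$ is Stein, $\lambda^{0,1}$ is $\bar\partial$-exact. So $\lambda$ differs by an exact form from $d^c\varphi$, with $\varphi$ strictly plurisubharmonic. Embed $X$ properly in $\C^N$ with $\nu>n$. The normal bundle is stably trivial, so it is trivial, and by the Oka principle it is holomorphically trivial. By Cartan's Theorem~B, there are entire functions $W_1,\dots,W_\nu$ vanishing on $X$ whose differentials frame the conormal bundle and satisfy $dz=\Omega\wedge dW$ along $X$.

Choose a ball $B\subset\C^N$ containing the projection of $Y$ to $X$ in its interior. Let $V_j$ generate the ideal of $X$ near $B$. A smooth extension of $\varphi$ plus a large multiple of $\sum|V_j|^2$ is strictly plurisubharmonic near $X\cap B$. Take its regularized maximum with $\epsilon'\log\sum|V_j|^2+|z|^2+C$, where $C$ is large and $\epsilon'$ is small. This gives a strictly plurisubharmonic extension $\tilde\varphi$ of $\varphi$ to a neighborhood of $B$.

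For $R>0$, take another regularized maximum to obtain a strictly plurisubharmonic function $\Psi$ on $\C^N$ that equals $\tilde\varphi+R|W|^2$ near the projection of $Y$, and equals $A|z|^2-A'$ outside $B$. Use a holomorphic retraction to $X$ and $w=\sqrt R\,W$ as coordinates near $X$. As $R\to\infty$, we have
\[
\Psi\to\varphi+|w|^2,\qquad R^{\nu/2}dz\to\Omega\wedge dw,
\]
smoothly near $Y$. For large $R$, Moser's argument gives an exact symplectic embedding of a neighborhood of $Y$ in $(\C^N,dd^c\Psi)$ that pulls $R^{\nu/2}dz$ back to within $\epsilon$ of $\Omega\wedge dw$.

The linear path from $A\,dd^c|z|^2$ to $dd^c\Psi$ consists of K\"ahler forms, and is constant outside $B$. By Moser's argument and a dilation, we may regard it instead as a path of holomorphic volume forms, for compatible complex structures, on the standard symplectic $\R^{2N}$. This path starts at a positive multiple of $dz$ and is constant outside a compact set. Extend it periodically and apply Proposition~\ref{deform}.
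\end{proof}

\subsection{Proofs of the main theorems}
Let $\Lambda_s$, $s\in[0,1]$, be a smooth path in $\cO$ with derivative $h_s$. Set
\[
L=\int_0^1\int_{\Lambda_s}|h_s|\real\Omega\,ds.
\]
Let $\theta_-$ and $\theta_+$ be the minimum and maximum of the phase of $\Lambda_0$. We now associate to the path two objects $I_\pm$ of an abelian category.

Extend $-h_s$ to a compactly supported Hamiltonian $H_s$ on $X$, and let $\hat\Lambda_s\subset X\times\R$ be the Legendrian lift with Hamiltonian $H_s$. Choose a smooth function $k_s>\max(H_s,0)$, constant outside a compact set, such that $\iint k_s\real\Omega\,ds$ is close to $L/2$. This is possible because $h_s$ has mean zero. Let $\Delta$ be the reciprocal of a large integer. For $p=(s,s',c)$ in the box
\[
\Pi=[0,1]\times[0,\Delta]\times[-A,A],
\]
let $\hat\Lambda_p$ be the image of $\hat\Lambda_s$ under the time $s'$ contact flow of $k_s$, translated by $c$. For small $\Delta$, all the underlying Lagrangians are positive, and the directions $(0,1,0)$ and $(-1,1,0)$ are nonnegative throughout $\Pi$. For large $A$, so are all directions $(s,s',A)$ with $|s|\leq1$ and $|s'|\leq\Delta$. Order $\Pi$ by the convex cone that these directions span. Let $\mathcal{Z}(p)$ be the integral of $\alpha\wedge\Omega$ over the trace of a path from $0$ to $p$. In particular,
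\begin{equation}\label{endcharge}
\mathcal{Z}(1,0,0)=i\big(\cC(\Lambda_0)-\cC(\Lambda_1)\big).
\end{equation}

Next we pass to $X\times\C^\nu$. Let $b:\R^\nu\to[0,1]$ be smooth, equal to $1$ on $[-\frac12,\frac12]^\nu$, and supported in a slightly larger cube. Let $M$ be large. The family $u\mapsto\hat\Lambda_{b(u/M)p}$ has a Legendrian suspension $\Sigma_p$ in $X\times\C^\nu\times\R$. If $j_u$ parametrizes the family, the suspension is given by $v=\alpha(\partial_uj_u)$. It is embedded, and it agrees with $\hat\Lambda_0\times\R^\nu$ for $|u_j|\geq M$. Its tangent planes are within $O(1/M)$ of products of $\R^\nu$ with tangent planes of the $\hat\Lambda_{bp}$. Increasing paths in $\Pi$ give nonnegative isotopies of $\Sigma_p$.

Let $A'$ bound $|t|$ on all the $\hat\Lambda_p$. Choose a standard Legendrian sphere in $J^1\R^\nu$ whose front has two sheets. We require that over $[-M,M]^\nu$ its lower sheet is the zero section and its upper sheet lies above $10A'$, and that all its Reeb chords are longer than $10A'$. Let $\Sigma$ be its product with $\hat\Lambda_0$. The Reeb chords of $\Sigma$ have the same lengths, because $\Lambda_0$ is embedded. Replace the part of the lower sheet of $\Sigma$ over $[-M,M]^\nu$ by the corresponding part of $\Sigma_p$, and add the copy $T_{5A'}\Sigma$. This gives a family of embedded closed Legendrians parametrized by $\Pi$.

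Transport this family to $J^1\R^N$ by Lemma~\ref{embed}, and let $\sigma$ be adapted to $\Omega'$. The Maslov class of $\Sigma$ vanishes. So~\ref{S4} gives Legendrian sheaves $G_p$, depending functorially on $p\in\Pi$. After a shift, the function $\theta_{G_p}$ takes values in $(-\pi/2,\pi/2)$ on the moving part, and is close there to the phase of the Lagrangians $\hat\Lambda_{bp}$. Set
\[
\cA=\cP[-\pi/2,\pi/2],\qquad Z=M^{-\nu}Z_{\Omega'},\qquad\ell=\real Z,
\]
and rescale $m_\sigma$ by the same factor. Thus $\ell$ is a nonnegative additive function on the abelian category $\cA$. By Lemma~\ref{lens},
\begin{equation}\label{heart}
\Cone(G_p\to G_{p'})\in\cA\quad\text{whenever }p\leq p'.
\end{equation}

Below, $o(1)$ denotes a quantity that can be made arbitrarily small by choosing successively $k$, $\Delta$, $b$, $M$, and the precision in Lemma~\ref{embed}. By~\ref{S5},
\begin{equation}\label{charge}
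Z(G_p)-Z(G_0)=\int_{\R^\nu}\mathcal{Z}(b(u)p)\,du+o(\Delta)=\mathcal{Z}(p)+o(\Delta),
\end{equation}
uniformly in $p$, where $o(\Delta)=\Delta\cdot o(1)$. The orientation of the characteristic cycle is the positive one, since~\eqref{heart} forces $\real Z(G_p)$ to increase with $p$.

Set $p_\pm=(0,0,\pm A)$ and $S_p=\Cone(G_{p_-}\to G_p)$. By~\eqref{heart}, for every $p$ with $c=0$, the object $S_p$ is a subobject of $S_{p_+}$ in $\cA$. Write $S_0$ and $S_1$ for the subobjects at $(0,0,0)$ and $(1,0,0)$. Define
\[
I_+=(S_0+S_1)/S_0,\qquad I_-=S_0/(S_0\cap S_1).
\]

\begin{lemma}\label{key}
The objects $I_\pm$ satisfy the following.
\begin{enumerate}[label=(\alph*)]
\item\label{keya} $Z(I_+)-Z(I_-)=i\big(\cC(\Lambda_0)-\cC(\Lambda_1)\big)+o(1)$.
\item\label{keyb} $\ell(I_\pm)\leq L/2+o(1)$.
\item\label{keyc} The phases of $I_+$ are at most $\theta_++o(1)$, and those of $I_-$ are at least $\theta_--o(1)$.
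\end{enumerate}
\end{lemma}
\begin{proof}
In the Grothendieck group, $I_+-I_-=S_1-S_0$. So~\ref{keya} follows from~\eqref{endcharge} and~\eqref{charge}.

For~\ref{keyb}, let $p_j=(j\Delta,0,0)$ and $p_j'=(j\Delta,\Delta,0)$. Then $p_j'\geq p_j$ and $p_j'\geq p_{j+1}$. The function $(S,S')\mapsto\ell((S+S')/S)$ on subobjects satisfies the triangle inequality. Hence, by~\eqref{charge},
\[
\ell(I_+)\leq\sum_j\ell(S_{p_j'}/S_{p_j})=\sum_j\Delta\int_{\Lambda_{j\Delta}}k_{j\Delta}\real\Omega+o(1)=L/2+o(1).
\]
The bound for $I_-$ follows from the real part of~\ref{keya}.

The object $I_+$ is a subobject of $S_{p_+}/S_0$, and $I_-$ is a quotient of $S_0$. Both $S_{p_+}/S_0$ and $S_0$ are cones of continuation morphisms along the $c$-axis, where the underlying Lagrangian is always $\Lambda_0$. So~\ref{keyc} follows from Lemma~\ref{lens}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{minimum}]
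By Lemma~\ref{key}\ref{keyc},
\begin{equation}\label{slopes}
\imaginary Z(I_+)\leq\tan\theta_+\cdot\ell(I_+)+o(1),\qquad\imaginary Z(I_-)\geq\tan\theta_-\cdot\ell(I_-)-o(1).
\end{equation}
Together with parts~\ref{keya} and~\ref{keyb}, this gives
\[
\cC(\Lambda_0)-\cC(\Lambda_1)\leq(\tan\theta_+-\tan\theta_-)L/2+o(1).
\]
Now take the infimum over paths.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{metric}]
In this proof, $C$ and $c$ denote positive constants that may depend on $X$, $\Lambda_0$ and $\Lambda_1$, but not on the path or on the choices above. Theorem~\ref{minimum}, applied in both directions, gives $|\cC(\Lambda_0)-\cC(\Lambda_1)|\leq CL$. By Lemma~\ref{key}\ref{keya} and~\eqref{slopes}, it follows that $|Z(I_\pm)|\leq CL+o(1)$. By Lemma~\ref{key}\ref{keyc}, each of $I_\pm$ has phases in an interval whose length is less than $\pi$ by a definite amount. So~\eqref{window} gives
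\begin{equation}\label{smallmass}
m_\sigma(I_\pm)\leq CL+o(1).
\end{equation}

Since $\Lambda_1\neq\Lambda_0$, there is a compactly supported function $f\geq0$ on $X$ that vanishes near $\Lambda_0$ and not identically on $\Lambda_1$. Take it so small that its flow keeps $\Lambda_1$ positive up to time one. Fix a function $\beta:\C^\nu\to[0,1]$, supported in $\{|w|<1/2\}$, with $\beta(0)=1$. Both $f$ and $\beta$ are chosen independently of the path. Let $\psi$ be the time one flow of $f\cdot\beta(w/M)$, transported to $\R^{2N}$. We may assume that its support was included in the set $Y$ of Lemma~\ref{embed}. Consider the additive function
\[
Z^\psi(G)=Z(\psi G)-Z(G).
\]
The flow fixes $G_{(0,0,0)}$, which is supported over $\Lambda_0\times\C^\nu$. It meets the support of $G_{(1,0,0)}$ only along $\Lambda_1\times\R^\nu$. So~\ref{S5} gives
\begin{equation}\label{separate}
\real\big(Z^\psi(I_+)-Z^\psi(I_-)\big)=\real Z^\psi(G_{(1,0,0)})\geq c-o(1).
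\end{equation}

It remains to bound $Z^\psi$ by mass. In the product metric of $X\times\C^\nu$, the differentials of $\psi^{\pm1}$ are bounded independently of the path, and so is the ratio $|\psi^*\Omega'|/|\Omega'|$. By Proposition~\ref{flows}\ref{fla}, the affine approximation of $\psi$ at $z$ takes $m_z$-mass to $m_{\psi(z)}$-mass with distortion at most $C$. On a ball $B(z,r)$, the map $\psi$ is the composite of this affine map with the flow of a Hamiltonian vanishing to third order at $z$. Cut off at scale $r$, this Hamiltonian has $\|H\|=O(r)$. The space of symplectic embeddings of a ball retracts onto the affine ones. So, on objects supported in the ball, the two actions agree up to a shift and a translation in $t$.

By Proposition~\ref{flows}\ref{fld} and Lemma~\ref{tiny}, if $r$ is small enough, then
\[
m_\sigma(\psi G)\leq Cm_\sigma(G)
\]
for all $G$ supported in a ball of radius $r$. The radius may depend on all the choices, but $C$ does not. Apply Lemma~\ref{local} to the mass of $\psi^{-1}\sigma$. It shows that the same inequality holds on $\cM$, with $C$ replaced by $C_NC$. Hence $|Z^\psi|\leq Cm_\sigma$. Combining this with~\eqref{smallmass} and~\eqref{separate}, we obtain $c\leq CL$. So $d_1(\Lambda_0,\Lambda_1)\geq c/C>0$.

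Finally, $\int_\Lambda\real\Omega$ is constant on $\cO$. So H\"older's inequality bounds $d_1$ by a constant multiple of $d_p$, for every $p\geq1$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AI} T. Asano and Y. Ike, \emph{Completeness of derived interleaving distances and sheaf quantization of non-smooth objects}, arXiv:2201.02598.

\bibitem{AI2} T. Asano and Y. Ike, \emph{A note on Hamiltonian stability for sheaves}, arXiv:2301.10598.

\bibitem{Br} T. Bridgeland, \emph{Stability conditions on triangulated categories}, Ann. of Math. \textbf{166} (2007), 317--345.

\bibitem{CSGO} F. Chazal, V. de Silva, M. Glisse and S. Oudot, \emph{The structure and stability of persistence modules}, Springer, 2016.

\bibitem{Chen} X. X. Chen, \emph{The space of K\"ahler metrics}, J. Differential Geom. \textbf{56} (2000), 189--234.

\bibitem{Chiu} S.-F. Chiu, \emph{Nonsqueezing property of contact balls}, Duke Math. J. \textbf{166} (2017), 605--655.

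\bibitem{Darvas} T. Darvas, \emph{The Mabuchi geometry of finite energy classes}, Adv. Math. \textbf{285} (2015), 182--219.

\bibitem{EP} Y. Eliashberg and L. Polterovich, \emph{Bi-invariant metrics on the group of Hamiltonian diffeomorphisms}, Internat. J. Math. \textbf{4} (1993), 727--738.

\bibitem{Gu} S. Guillermou, \emph{Sheaves and symplectic geometry of cotangent bundles}, Ast\'erisque \textbf{440} (2023).

\bibitem{GKS} S. Guillermou, M. Kashiwara and P. Schapira, \emph{Sheaf quantization of Hamiltonian isotopies and applications to nondisplaceability problems}, Duke Math. J. \textbf{161} (2012), 201--245.

\bibitem{GS} S. Guillermou and P. Schapira, \emph{Microlocal theory of sheaves and Tamarkin's non displaceability theorem}, Homological mirror symmetry and tropical geometry, Springer, 2014, 43--85.

\bibitem{HKKP} F. Haiden, L. Katzarkov, M. Kontsevich and P. Pandit, \emph{Towards categorical K\"ahler geometry}, arXiv:2609.00978.

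\bibitem{HRS} D. Happel, I. Reiten and S. Smal\o, \emph{Tilting in abelian categories and quasitilted algebras}, Mem. Amer. Math. Soc. \textbf{120} (1996).

\bibitem{Joyce} D. Joyce, \emph{Conjectures on Bridgeland stability for Fukaya categories of Calabi-Yau manifolds, special Lagrangians, and Lagrangian mean curvature flow}, EMS Surv. Math. Sci. \textbf{2} (2015), 1--62.

\bibitem{KapS} A. Kapota and J. P. Solomon, \emph{Toward the abelian category of positive Lagrangians}, arXiv:2611.17282.

\bibitem{KS} M. Kashiwara and P. Schapira, \emph{Sheaves on manifolds}, Springer, 1990.

\bibitem{KS2} M. Kashiwara and P. Schapira, \emph{Persistent homology and microlocal sheaf theory}, J. Appl. Comput. Topol. \textbf{2} (2018), 83--113.

\bibitem{Kuo} C. Kuo, \emph{Wrapped sheaves}, Adv. Math. \textbf{415} (2023), 108882.

\bibitem{KuoLi} C. Kuo and W. Li, \emph{Spherical adjunction and Serre functor from microlocalization}, arXiv:2210.06643.

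\bibitem{CLi} C. Li, \emph{A real reduction of the manifold of Bridgeland stability conditions}, arXiv:2506.21995.

\bibitem{YLi} Y. Li, \emph{Thomas-Yau conjecture and holomorphic curves}, arXiv:2203.01467.

\bibitem{Liu} Y. Liu, \emph{Stability conditions on product varieties}, J. Reine Angew. Math. \textbf{770} (2021), 135--157.

\bibitem{MM} P. W. Michor and D. Mumford, \emph{Vanishing geodesic distance on spaces of submanifolds and diffeomorphisms}, Doc. Math. \textbf{10} (2005), 217--245.

\bibitem{RS} Y. A. Rubinstein and J. P. Solomon, \emph{The degenerate special Lagrangian equation}, Adv. Math. \textbf{310} (2017), 889--939.

\bibitem{S1} J. P. Solomon, \emph{The Calabi homomorphism, Lagrangian paths and special Lagrangians}, Math. Ann. \textbf{357} (2013), 1389--1424.

\bibitem{S2} J. P. Solomon, \emph{Curvature of the space of positive Lagrangians}, Geom. Funct. Anal. \textbf{24} (2014), 670--689.

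\bibitem{SYav} J. P. Solomon and B. Yavetz, \emph{Quantization of positive Lagrangians}, arXiv:2610.20177.

\bibitem{SY} J. P. Solomon and A. M. Yuval, \emph{Geodesics of positive Lagrangians in Milnor fibers}, arXiv:1501.00972.

\bibitem{SY2} J. P. Solomon and A. M. Yuval, \emph{Geodesics of positive Lagrangians from special Lagrangians with boundary}, arXiv:2006.06058.

\bibitem{Tam} D. Tamarkin, \emph{Microlocal condition for non-displaceability}, Algebraic and analytic microlocal analysis, Springer, 2018, 99--223.

\bibitem{Tam2} D. Tamarkin, \emph{Microlocal category}, arXiv:1511.08961.

\bibitem{Zhou} P. Zhou, \emph{Sheaf quantization of Legendrian isotopy}, Compos. Math. \textbf{159} (2023), 419--435.

\end{thebibliography}

\end{document}
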